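\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cFS}{\mathcal{FS}}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\liel}{\mathfrak l}
\newcommand{\liep}{\mathfrak p}
\newcommand{\Hom}{\operatorname{Hom}}
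\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Fukaya--Seidel categories and category $\cO$]{Fukaya--Seidel categories of symplectic resolutions\\ and category $\cO$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a conical symplectic resolution with a Hamiltonian $\CC^\times$-action having finitely many fixed points. The moment map is a holomorphic Morse function on the affine deformation of $X$. We show that its Fukaya--Seidel category is the derived category of a highest weight category over the integers. When $X$ is polarised, as quiver varieties and Slodowy varieties are, this highest weight category complexifies to the category $\cO$ of Braden, Licata, Proudfoot and Webster. As an application, the principal block of parabolic category $\cO$, for any parabolic in any semisimple Lie algebra, is realised in the Fukaya--Seidel category of a linear function on a nilpotent slice.
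\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Summary}
We do three things.
\begin{itemize}
\item We identify the Fukaya--Seidel category of the affine deformation of a conical symplectic resolution with a partially wrapped category of the resolution itself (Sections \ref{s:setup}--\ref{s:compare}).
\item We prove that this category is the derived category of a quasi-hereditary algebra over $\ZZ$ (Sections \ref{s:thimbles}--\ref{s:algebra}).
\item For polarised resolutions we identify the complex representations of that algebra with category $\cO$, and we specialise to nilpotent slices (Sections \ref{s:RH}--\ref{s:slices}).
\end{itemize}

\subsection{Context}
Braden, Licata, Proudfoot and Webster \cite{BLPW} attach a category $\cO$ to a quantised conical symplectic resolution $X$ with a Hamiltonian action of $\bT=\CC^\times$ having finitely many fixed points. Its objects are modules supported on the attracting Lagrangian $X^+$. Blocks of Bernstein--Gelfand--Gelfand category $\cO$, together with their parabolic and singular versions, arise in this way. There is a long-standing expectation, recorded in \cite{CGH}, that $D^b(\cO)$ is a Fukaya--Seidel category.

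This was known for three families. For cotangent bundles of flag varieties it follows from Beilinson--Bernstein localisation, the Riemann--Hilbert correspondence and \cite{NZ,GPS3}. Mak and Smith \cite{MS} treated type $A$ nilpotent slices with two Jordan blocks, by counting holomorphic curves in Hilbert schemes. They asked for an extension to other parabolics and other Lie algebras, and for a Lie-theoretic description of their Lefschetz fibration. C\^ot\'e, Gammage and Hilburn \cite{CGH} treated hypertoric varieties, by computing both sides.

In general, C\^ot\'e, Kuo, Nadler and Shende \cite{CKNS1,CKNS2} construct a perverse $t$-structure on microsheaves and a Riemann--Hilbert correspondence for its heart. This embeds abelian categories of regular modules in Fukaya categories. As pointed out in \cite[Remark 1.3]{CKNS2} and in \cite{CGH}, it leaves open whether the Fukaya category is the derived category of that heart. For a general holomorphic skeleton the answer is no; the zero-section of $T^*\mathbb P^1$ is a counterexample. We show that for $X^+$ the answer is yes.

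\subsection{Main results}
An ample line bundle on $X$ determines a deformation $(Y_t)_{t\in\CC}$ with $Y_0=X$ and with $Y_t$ affine for $t\neq0$. Put $Y=Y_1$. The complex moment map $\pi:Y\to\CC$ of $\bT$ has one nondegenerate critical point for each fixed point $p_\alpha\in X$. We write $\cFS(\pi)$ for the partially wrapped Fukaya category of the Stein manifold $Y$, stopped at a page of the open book $\arg\pi$ at infinity (see Section \ref{s:compare}). We write $D^\pi$ for the split-closed derived category, and $\Lambda$ for the boundary at infinity of $X^+$.

As $t\to0$, the attracting cell of the $\alpha$-th fixed point of $Y_t$ specialises to a cycle $\sum_\beta n_{\alpha\beta}[\overline{X^+_\beta}]$, where the $X^+_\beta$ are the attracting cells of $X$. Up to sign, this cycle is the stable envelope of Maulik and Okounkov \cite[Section 3.7]{MO}.

\begin{theorem}\label{t:hw}
Let $X$ be a conical symplectic resolution with a Hamiltonian $\bT$-action having finitely many fixed points, and fix any background class in $H^2(X;\ZZ/2)$. There are quasi-equivalences
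\[
D^\pi\cFS(\pi)\simeq D^\pi\cW(X,\Lambda)\simeq D^b(\mathrm{mod}\text{-}A),
\]
where $A$ is a split quasi-hereditary $\ZZ$-algebra, concentrated in degree zero, with weight set $X^\bT$. There are orthogonal idempotents $e_\alpha$ with sum $1$ such that $e_\beta Ae_\gamma$ is free of rank $\sum_\alpha n_{\alpha\beta}n_{\alpha\gamma}$. The standard and costandard modules are represented by the attracting cells of $Y_t$, for small real $t$ of the two possible signs.
\end{theorem}

We call $X$ \emph{polarised} if the following two conditions hold.
\begin{itemize}
\item After adding a trivial symplectic bundle, $TX$ has a topological complex Lagrangian subbundle $T^{1/2}$.
\item Some algebraic $\CC^\times$-action, commuting with $\bT$ and with the conical action, scales the symplectic form with weight one. It need not be contracting.
\end{itemize}
Nakajima quiver varieties and hypertoric varieties, with $\bT$ in their usual tori, are polarised because they are reductions of cotangent bundles. Slodowy varieties are discussed in Section \ref{s:slices}.

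\begin{theorem}\label{t:O}
Suppose in addition that $X$ is polarised, and take the background class $b=c_1(T^{1/2})$ mod $2$. Let $\cO$ be the geometric category $\cO$ of the quantisation with period $\frac12c_1(\mathcal K)$, where $\mathcal K$ is any line bundle with $c_1(\mathcal K)\equiv b$. Then $\cO$ is equivalent to the category of finite-dimensional left $A\otimes\CC$-modules. Consequently, over $\CC$,
\[
D^\pi\cFS(\pi)^{op}\simeq D^b(\cO).
\]
\end{theorem}

For a cotangent bundle these are the periods of differential operators twisted by line bundles.

\begin{remark}
Theorem \ref{t:hw} uses Floer theory alone. In Theorem \ref{t:O}, the subbundle $T^{1/2}$ is needed to quote \cite{GPS3}, and the weight one action is used once, in Proposition \ref{p:betti}. We do not treat other periods, which should correspond to $B$-fields.
\end{remark}

\subsection{Consequences}
Let $\lieg$ be a complex semisimple Lie algebra, and let $\liep$ be a parabolic subalgebra with Levi factor $\liel$. Let $e$ be a principal nilpotent of $\liel$, with Slodowy slice $S_e\subset\lieg$, and let $\chi$ be the adjoint quotient map. Choose a regular dominant integral weight $\eta$ and an integral central element $\nu\in\liel$ with centraliser $\liel$. Using the Killing form, set
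\[
Y_e=S_e\cap\chi^{-1}(\chi(\eta)),\qquad \pi_\nu:Y_e\to\CC,\quad\pi_\nu(x)=\langle\nu,x\rangle .
\]
Let $A^\liep$ be the Koszul graded algebra whose modules form the principal block $\cO^\liep_0$ of parabolic category $\cO$ \cite{BGS}. We view it as a dg algebra with zero differential.

\begin{corollary}\label{c:slices}
Over $\CC$, the category $D^\pi\cFS(\pi_\nu)$ is quasi-equivalent to the category of perfect $A^\liep$-modules. It is also the bounded derived category of a singular integral block of category $\cO$ whose stabiliser is the Weyl group of $\liel$.
\end{corollary}

For a two-block parabolic in $\mathfrak{sl}_m$, the algebra $A^\liep$ is the extended arc algebra, and $\pi_\nu$ is a multiple of the trace of the first diagonal block. That trace is the fibration used in \cite{MS}. So Corollary \ref{c:slices} answers both questions of Mak and Smith. They define the Fukaya--Seidel category by a directed algebra of thimbles, whereas we use stops throughout, as in \cite{GPS2,CGH}.

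Theorems \ref{t:hw} and \ref{t:O} also give a result about category $\cO$ itself: at these periods it has a highest weight integral form, and hence a version in every characteristic.

\subsection{Outline of the paper}
Section \ref{s:setup} fixes notation. Section \ref{s:compare} interpolates linearly between a K\"ahler form on $Y$ and the real part of the holomorphic symplectic form. This replaces hyperk\"ahler rotation, so no hyperk\"ahler metric is needed.

Section \ref{s:thimbles} contains the main construction. The attracting cells of $Y_t$ are closed holomorphic Lagrangians. We transport them to $X$ and give them cylindrical ends, in such a way that all wrapping takes place away from the cocores. Their Floer complexes with the cocores then lie in a single degree. The link between holomorphic Lagrangians and perversity was found by Jin for cotangent bundles \cite{Jin}; see also \cite{SV}. The degeneration of the cells is the one used in \cite{MO}. Section \ref{s:algebra} compares the two signs of $t$ and proves Theorem \ref{t:hw}.

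Section \ref{s:RH} deduces Theorem \ref{t:O} from the Riemann--Hilbert correspondence of \cite{CKNS2}, and Section \ref{s:slices} proves Corollary \ref{c:slices}.

\section{Twistor deformations and stops}\label{s:setup}

\subsection{The deformation}
A conical symplectic resolution is a smooth variety $X$ of dimension $2d>0$, with an algebraic symplectic form $\omega$ and an action of $\bS=\CC^\times$ which scales $\omega$ with weight $n>0$. One requires that $X\to\operatorname{Spec}\CC[X]$ is projective and birational, and that $\bS$ contracts the target to a point. We assume $\bT$ commutes with $\bS$. Recall that $X$ is simply connected and that its structure sheaf has no higher cohomology.

Let $E$ and $v$ be the real vector fields generating $\RR_{>0}\subset\bS$ and $\RR_{>0}\subset\bT$. Put $\lambda=\iota_E\omega/n$ and $\theta=\re\lambda$. Then $(X,\theta)$ is a Liouville manifold with Liouville field $Z=E/n$. We denote the flow of $Z$ by $Z^s$, and the complex structure by $I$. Hamiltonian vector fields are defined by $\iota_{X_H}d\theta=-dH$, so that $\theta(X_H)=ZH$.

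Fix an $\bS\times\bT$-linearised ample line bundle. Its twistor deformation (\cite[Section 2]{Kal}, \cite{Nam}, \cite[Section 2]{BPW}) consists of the following $\bS\times\bT$-equivariant data.
\begin{itemize}
\item A smooth morphism $t:\cX\to\CC$ with fibres $Y_t$, where $Y_0=X$. The map from $\cX$ to the cone $\operatorname{Spec}\CC[\cX]$ is projective, and is an isomorphism over $t\neq0$.
\item An extension $\cP\to\cX$ of the $\CC^\times$-bundle of our line bundle.
\item A symplectic form $\Omega_\cP$ on $\cP$, of weight $n$ for $\bS$ and invariant under $\bT$. The structure group acts with moment map $t$.
\end{itemize}
Thus $Y_t$ has a reduced symplectic form $\Omega_t$, with $\Omega_0=\omega$. Write $\tilde Z=E/n$ on $\cX$ and on $\cP$, and put $\lambda_\cP=\iota_{\tilde Z}\Omega_\cP$. The moment map of $\bT$ is $\mu=\lambda_\cP(v)$, and $\pi=\mu|_{Y_1}$. We set $H=\re\mu$. Its Hamiltonian vector field for $\re\Omega_t$ is $v$.

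Let $r:\cP\to\RR$ be the logarithm of a Hermitian norm. Over $\cX_\RR=t^{-1}(\RR)$ the form
\begin{equation}\label{eq:Theta}
\Theta=\re\lambda_\cP-t\,dr
\end{equation}
is invariant and horizontal, so it descends to $\cX_\RR$. Its restriction $\theta_t$ to $Y_t$ is a primitive of $\re\Omega_t$, and $\theta_0=\theta$.

Choose generators $z_0=t,z_1,\dots,z_m$ of $\CC[\cX]$, with $\bS$-weights $a_l>0$ and $\bT$-weights $b_l$. Define $\psi$ on $\CC^{m+1}$ by $\psi(0)=0$ and
\[
\textstyle\sum_l|z_l|^2\psi^{-2a_l/n}=1 .
\]
Away from the origin, $\psi$ is smooth and invariant under the compact torus, and $\tilde Z\psi=\psi$. It is also strictly plurisubharmonic there. Indeed $dd^c\log\psi$ is positive on the complex tangencies of the unit sphere, and its kernel is the direction of the $\bS$-orbit, on which $d\psi\wedge d^c\psi$ is positive. Here $d^c\psi=-d\psi\circ I$. We regard $\psi$ as a proper function on $\cX$, and identify $\partial_\infty X$ with $X\cap\{\psi=1\}$.

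\subsection{Cells}
The fixed points extend to sections $p_\alpha(t)$, and $\mu(p_\alpha(t))=c_\alpha t$, where $c_\alpha$ is the weight of $\bT$ on the fibre of $\cP$. Let $\cX^+_\alpha$ and $\cX^-_\alpha$ be the sets of $x$ for which $a\cdot x$ converges to the $\alpha$-th section as $a\in\bT$ tends to $0$ and to $\infty$ respectively. They are locally closed, and smooth over $\CC$. Their fibres $Y^\pm_{\alpha,t}$ are Lagrangian affine spaces on which $\bT$ acts linearly and $\mu=c_\alpha t$. Write
\[
X^\pm_\alpha=Y^\pm_{\alpha,0},\qquad X^\pm=\textstyle\bigcup_\alpha X^\pm_\alpha,\qquad\Lambda^\pm=\partial_\infty X^\pm,\qquad\Lambda=\Lambda^+.
\]
The compact core $\{\psi=0\}$ lies in $X^+$, so $X^+$ is the relative core of the stop $\Lambda$.

By ampleness, the weight $c_\alpha$ is strictly monotone along complete $\bT$-invariant curves. Inverting the structure group changes the signs of $t$ and of every $c_\alpha$. We may therefore assume that $c_\beta<c_\alpha$ whenever a nonconstant orbit runs from $p_\alpha$ (at $a=0$) to $p_\beta$ (at $a=\infty$). Number the fixed points so that $c_1\le\dots\le c_N$, and define $X^+_{\le\alpha}$ and $X^-_{\ge\alpha}$ as the corresponding unions of cells.

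\begin{lemma}\label{l:cells}
\begin{enumerate}
\item For $t\ne0$ the cells $Y^\pm_{\alpha,t}$ are closed. The intersection $Y^+_{\alpha,t}\cap Y^-_{\beta,t}$ is one transverse point if $\alpha=\beta$, and is empty otherwise.
\item We have $\overline{\cX^+_\alpha}\cap X\subset X^+_{\le\alpha}$ and $\overline{\cX^-_\alpha}\cap X\subset X^-_{\ge\alpha}$. The sets on the right are closed, and meet only at $p_\alpha$. Moreover $n_{\alpha\alpha}=1$, and $n_{\alpha\beta}=0$ for $\beta>\alpha$.
\item There is $\delta_0>0$ with $\pm v(\log\psi)\ge\delta_0$ on $X^\pm\cap\{\psi>0\}$. Under the forward flow of $v$, compact subsets of $\partial_\infty X\setminus\Lambda^-$ converge uniformly to $\Lambda^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $Y_t$ is affine.

For (2), suppose $x_j\in\cX^+_\alpha$ converge to $x\in X$. The coordinates with $b_l<0$ vanish at $x_j$, so the half-orbits $\{a\cdot x_j:|a|\le1\}$ stay in a compact set. A subsequence converges to a broken orbit in $X$ from $p_\alpha$ to $x$, whence $x\in X^+_{\le\alpha}$. The argument for $\cX^-_\alpha$ is the same, and closedness follows. A non-fixed point of $X^+_\gamma\cap X^-_\beta$ forces $\beta<\gamma$, which gives the claim about the intersection. Finally $n_{\alpha\alpha}=1$ because $\cX^+_\alpha$ is smooth over $\CC$ and open in its closure.

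For (3), the $\bT$-fixed locus of $\operatorname{Spec}\CC[X]$ is finite and $\bS$-invariant, so it is the vertex. Hence $X^+$ is cut out of $X$ by the $z_l$ with $b_l<0$, and equally by those with $b_l\le0$; similarly for $X^-$. The first claim follows by differentiating the equation for $\psi$. If $x\notin X^-$, some coordinate of positive weight is nonzero at $x$. So $\psi\to\infty$ along the forward orbit, while the coordinates with $b_l\le0$ stay bounded. They tend to zero after rescaling to $\psi=1$, uniformly on compact sets.
\end{proof}

\subsection{Floer theory}
We use the partially wrapped categories of \cite{GPS1,GPS2}, over $\ZZ$. Objects are exact cylindrical Lagrangian branes, and $\Hom$ denotes the graded cohomology of a morphism complex. A \emph{cocore} of a component of the smooth locus of the relative core is a cylindrical Lagrangian which meets the relative core exactly once, transversely, in that component. We need four facts.
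\begin{itemize}
\item[(F1)] For a Liouville hypersurface $F$, the category $\cW(X,F)$ is invariant under deformations of the Liouville pair. It is unchanged when $F$ is replaced by its core (\cite[Section 3]{GPS1}, \cite[Corollary 3.9]{GPS2}).
\item[(F2)] Isotopies whose boundaries avoid $\Lambda$ give quasi-isomorphic objects. Suppose $K$ has a positive isotopy whose boundary avoids $\Lambda\cup\partial_\infty L$ and converges to $\Lambda$. Then $\Hom(K,L)=HF(K,L)$. The same holds for a negative isotopy of $L$ avoiding $\Lambda\cup\partial_\infty K$. This is the cofinality criterion \cite[Lemma 2.2]{GPS2}, combined with invariance of $HF$ under isotopies which keep the two boundaries disjoint.
\item[(F3)] Suppose every component has a cocore. A Lagrangian which meets the relative core only at smooth points, transversely, is quasi-isomorphic to a twisted complex with one term for each intersection point. That term is a shift of the cocore of the corresponding component. This is the content of the proof of \cite[Theorem 1.14]{GPS2}; see also \cite{CDGG}.
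\item[(F4)] The K\"unneth functor is fully faithful, the relative core of a product being the product of the relative cores \cite[Theorem 1.5]{GPS2}.
\end{itemize}

The complex Lagrangian Grassmannian is simply connected. So $(Y_t,\re\Omega_t)$ has a grading structure, continuous in $t$, in which every holomorphic Lagrangian has a canonical grading. The space of transverse pairs of complex Lagrangian planes is connected, so all such pairs have the same index. Exchanging the planes shows that this index is $d$.

\section{Comparing Fukaya--Seidel categories}\label{s:compare}

\subsection{Pages}
Call a pair $(H,G)$ of functions on the boundary of a Liouville domain \emph{positive} if their homogeneous extensions of degree one satisfy $dG(X_H)>0$ everywhere.

\begin{lemma}\label{l:page}
If $(H,G)$ is positive and $\delta>0$ is small, then the \emph{page} $F=\{H=0,\ G\ge\delta\}$ is a Liouville hypersurface. Its Liouville field is a positive multiple of the projection of $-X_H$.
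\end{lemma}

\begin{proof}
The locus $\{H=0,\ G=1\}$ in the symplectisation is a symplectic submanifold, with Liouville field $Z-X_H/dG(X_H)$. It projects diffeomorphically to the subset $\{H=0,\ G>0\}$ of the boundary, and the Liouville form becomes $\theta/G$. Where $G=0$, the projection of $X_H$ increases $G$. So the Liouville field points outwards along $G=\delta$.
\end{proof}

A path of Liouville domains with positive pairs therefore gives a deformation of Liouville pairs. Rotating $(H,G)$ in the plane is one such path, so the direction of the page does not matter.

\begin{proposition}\label{p:deform}
For large $R$, the set $Y\cap\{\psi\le R\}$ is a Liouville domain for $d^c\psi$, and $(\re\pi,\im\pi)$ is positive. The resulting Liouville pair is deformation equivalent to a pair $(X,F)$ in which $F$ has core $\Lambda$.
\end{proposition}

We define $\cFS(\pi)$ to be the partially wrapped category of this pair. By (F1),
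\begin{equation}\label{eq:FS}
\cFS(\pi)\simeq\cW(X,\Lambda).
\end{equation}
In particular it is independent of $R$ and of the generators $z_l$.

\subsection{Interpolating the symplectic forms}

\begin{proof}[Proof of Proposition \ref{p:deform}]
After rescaling, we may work on $Y_t\cap\{\psi\le1\}$ with $t=1/R$. Put $\sigma=dd^c\psi$, and for $s\in[0,1]$ set
\[
\theta_{t,s}=(1-s)\theta_t+s\,d^c\psi,\qquad\omega_s=(1-s)\re\Omega_t+s\sigma,\qquad G_s=(1-s)\,v(\psi)+s\im\mu .
\]
We follow the path $(0,0)\to(t,0)\to(t,1)$ in the parameters. Write $|w|^2=\sigma(w,Iw)$. Since $\re\Omega_t(w,Iw)=0$, we have $\omega_s(w,Iw)=s|w|^2$. So $\omega_s$ is symplectic along the path.

The difficulty is that $|\cdot|$ degenerates along the exceptional locus as $t\to0$. Fix a smooth metric $\|\cdot\|$ on $\cX$. All estimates below are made near $\{\psi=1\}$, with constants independent of $s$ and of small $t$.

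\emph{Step 1: bounds on Hamiltonian fields.} Call a function \emph{ambient} if it is pulled back from a smooth function on $\CC^{m+1}\setminus0$. The functions $\psi$, $H$ and $G_s$ are ambient, and homogeneous of degree one for $\tilde Z$. An ambient function $g$ satisfies $|dg(w)|\le C|w|$. We claim that its $\omega_s$-Hamiltonian field satisfies
\begin{equation}\label{eq:bound}
|X_g|+(1-s)\|X_g\|\le C .
\end{equation}
For $s\le\frac12$, the form $\omega_s$ is nondegenerate even at $t=0$. Indeed a null vector has $s|w|^2=0$, so it is null for the semidefinite form $s\sigma$, and hence for $\re\omega$. Compactness then gives \eqref{eq:bound}. For $s\ge\frac12$, the identity $s|X_g|^2=-dg(IX_g)$ bounds $|X_g|$. The identity $(1-s)\iota_{X_g}\re\Omega_t=-dg-s\,\iota_{X_g}\sigma$ then bounds $(1-s)\|X_g\|$.

\emph{Step 2: the Liouville field.} Let $V$ be a smooth lift of $\partial_t$ to $\cX_\RR$, and put $Z'=\tilde Z-tV$. This is tangent to the fibres. The form $\theta_t-\iota_{Z'}\re\Omega_t$ is smooth in $t$ and vanishes at $t=0$. Also $d^c\psi-\iota_{Z'}\sigma=t\,\iota_V\sigma$. Hence
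\[
|\theta_{t,s}(w)-\omega_s(Z',w)|\le Ct\big(|w|+(1-s)\|w\|\big).
\]
Let $Z_{t,s}$ be the Liouville field of $\theta_{t,s}$. For $g$ ambient and homogeneous of degree one, \eqref{eq:bound} gives
\[
Z_{t,s}\,g=\theta_{t,s}(X_g)=Z'g+O(t)=g+O(t).
\]
Taking $g=\psi$ shows that we have a path of Liouville domains. Furthermore, along the boundary, the $Z_{t,s}$-homogeneous extension of $g$ has differential $dg+O(t)\,d\psi$. Poisson brackets of ambient functions are bounded, by \eqref{eq:bound}. So to prove that $(H,G_s)$ is positive for small $t$, it suffices to bound $dG_s(X_H)$ below by a positive constant.

\emph{Step 3: positivity.} The Cauchy--Riemann equations give $d(\im\mu)(X_H)=-dH(IX_H)=s|X_H|^2$. The field $Iv$ generates the unit circle of $\bT$. It preserves $H$, and
\[
\iota_{Iv}\,\omega_s=(1-s)\,d(\im\mu)-s\,d(v\psi).
\]
Evaluating on $X_H$ gives $d(v\psi)(X_H)=(1-s)|X_H|^2$; the case $s=0$ follows by continuity. Thus
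\[
dG_s(X_H)=\big(s^2+(1-s)^2\big)|X_H|^2 .
\]
Now let $z$ be $z_l$ or $\sqrt{-1}\,z_l$, and define $w$ by $\iota_w\Omega_t=-dz$. Then $d\mu(w)=-b_lz$, so
\[
b_l\re z=\omega_s(X_H,w)=s\,\sigma(X_H,w)+(1-s)\re dz(X_H).
\]
Therefore $|b_lz_l|\le C|X_H|$. The $z_l$ with $b_l\ne0$ have no common zero on $X\cap\{\psi=1\}$. So $|X_H|$ is bounded below for small $t$, as required.

\emph{Step 4: the core.} At $(t,s)=(0,0)$ the page is $\{H=0,\ v(\log\psi)\ge\delta\}$, and its Liouville field is directed by $-v$. Take $\delta<\delta_0$. By Lemma \ref{l:cells}(3), the core of the page contains $\Lambda$. Conversely, if $v(\log\psi)\ge\delta$ along the whole backward orbit of $x$, then $\psi\to0$ along it, and $x\in X^+$.
\end{proof}

\section{Holomorphic thimbles}\label{s:thimbles}

\subsection{Overview}
For a K\"ahler form, the thimbles of $\mu$ over vertical rays are the stable and unstable manifolds of the Hamiltonian flow of $\re\mu$. For the form $\re\Omega_t$, those manifolds are the holomorphic cells $Y^\pm_{\alpha,t}$. We now turn them into objects of $\cW(X,\Lambda)$. They are not cylindrical, and the attracting ones are asymptotic to the stop. A suitable Hermitian norm in \eqref{eq:Theta} deals with both problems.

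We describe the construction for $t>0$. For $t<0$, apply it after inverting the structure group of $\cP$. The only effect on the statements is to replace $c_\alpha$ by $-c_\alpha$.

\subsection{Parallel transport}
The group $\RR_{>0}\subset\bS$ acts freely and properly on $\{\psi>0\}$, so there is an invariant log-norm $r_0$ over that set. Choose $r$ equal to $r_0+k\log\psi$ over $\{\psi\ge1\}$. The function $v(r)$ descends to $\cX$, and is $\tilde Z$-invariant on $\{\psi\ge1\}$. By Lemma \ref{l:cells}(3) we can fix $k$ so large that
\begin{equation}\label{eq:k}
\pm\,(v(r)-c_\alpha)>1\quad\text{on }X^\pm\cap\{\psi\ge1\},\text{ for all }\alpha .
\end{equation}

Let $V$ span the kernel of $d\Theta$, with $V(t)=1$. On $\{\psi\ge1\}$ we have $L_{\tilde Z}\Theta=\Theta$, so $[\tilde Z,V]=-V$ and $V(\psi)$ is bounded. Thus $V$ is complete, and its flow gives symplectomorphisms
\[
\Phi_t:(X,\re\omega)\to(Y_t,\re\Omega_t).
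\]
For small $t_0>0$ they satisfy
\begin{equation}\label{eq:scale}
\Phi_t(Z^sx)=\tilde Z^s\,\Phi_{e^{-s}t}(x)\qquad\text{for }\psi(x)\ge2,\quad s\ge0,\quad0\le t\le t_0 .
\end{equation}
Put $H_t=H\circ\Phi_t$ and $w_t=v(r)\circ\Phi_t$. Over $\cX_\RR$ we have $\re\Omega_\cP=d\Theta+dt\wedge dr$. Contracting with $v$ and $V$ gives $V(H)=v(r)$. Together with \eqref{eq:scale}, this shows
\begin{equation}\label{eq:Ht}
\partial_tH_t=w_t,\qquad ZH_t=H_t-t\,w_t\qquad\text{on }\{\psi\ge2\}.
\end{equation}

Fix $R\ge2$. Choose disjoint closed neighbourhoods of $\Lambda^+$ and $\Lambda^-$, and let $N^\pm\subset\{\psi\ge R\}$ be the cones over them. By \eqref{eq:k} and \eqref{eq:scale}, after shrinking these neighbourhoods and $t_0$,
\begin{equation}\label{eq:w}
\pm\,(w_t-c_\alpha)>1\quad\text{on }N^\pm,\text{ for all }\alpha\text{ and }0\le t\le t_0 .
\end{equation}

Let $K=\Phi_t^{-1}(Y^\pm_{\alpha,t})$. This is a properly embedded Lagrangian on which $H_t=c_\alpha t$. Lemma \ref{l:cells}(2) and \eqref{eq:scale} have two consequences. For small $t$ we have $K\cap\{\psi\ge R\}\subset N^\pm$. For fixed $t$, the projection of $K\cap\{\psi\ge R'\}$ to $\partial_\infty X$ converges to $\Lambda^\pm$ as $R'\to\infty$. From \eqref{eq:Ht} and \eqref{eq:w} we get
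\begin{equation}\label{eq:signs}
\mp H_0>0\quad\text{and}\quad\mp ZH_t>t\qquad\text{on }N^\pm\cap\{H_t=c_\alpha t\}.
\end{equation}
In particular, each Liouville ray in $N^\pm$ meets $\{H_t=c_\alpha t\}$ at most once, and does so transversely. Beyond that point $\mp(H_t-c_\alpha t)>0$.

\subsection{Cylindrical ends}
Let $f$ be a primitive of $-\theta|_K$. The field $\pm X_{H_t}$ is linear and expanding on $K\cong\CC^d$. By \eqref{eq:signs}, it satisfies $df(\pm X_{H_t})=\mp ZH_t>t$ on $K\cap\{\psi\ge R\}$. So $f$ is proper and bounded below. If $C$ exceeds the maximum of $f$ on $K\cap\{\psi\le R\}$, every nonconstant trajectory crosses $\{f=C\}$ exactly once, and $\{f\le C\}$ is a ball.

Fix a smooth embedded curve $\Gamma$ in the plane, with both coordinates nondecreasing, which begins with $(-\infty,0]\times\{0\}$ and ends with $\{1\}\times[1,\infty)$. For $C$ as above, put
\[
K(C)=\{Z^sx\ :\ x\in K,\ (f(x)-C,\,s)\in\Gamma\}.
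\]

\begin{lemma}\label{l:cyl}
$K(C)$ is an embedded exact cylindrical Lagrangian disc. It agrees with $K$ in $\{\psi\le R\}$, and the rest of it lies in $N^\pm\cap\{\mp H>0\}$. The boundaries $\partial_\infty K(C)$ are pairwise disjoint. As $C$ increases they move by a negative isotopy, and they converge to $\Lambda^\pm$ as $C\to\infty$.
\end{lemma}

\begin{proof}
By the remark after \eqref{eq:signs}, the map $(x,s)\mapsto Z^sx$ is an injective immersion on $(K\cap\{\psi\ge R\})\times[0,\infty)$. This gives embeddedness and the disjointness of the boundaries. The map pulls $d\theta$ back to $-e^sds\wedge df$, which vanishes on the preimage of $\Gamma$. The boundary $\partial_\infty K(C)$ is the projection of $\{f=C+1\}$, and it moves negatively because $\theta|_K=-df$. The remaining claims follow from \eqref{eq:signs}, the homogeneity of $H$ and the properness of $f$.
\end{proof}

Since $H$ vanishes on $X^\pm$, these boundaries avoid $\Lambda^+\cup\Lambda^-$. So $K(C)$ is an object of $\cW(X,\Lambda)$, independent of $C$ by (F2). We call it $L^\varepsilon_\alpha$ if it comes from $Y^+_{\alpha,t}$, and $M^\varepsilon_\alpha$ if it comes from $Y^-_{\alpha,t}$. Here $\varepsilon\in\{+,-\}$ is the sign of $t$.

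\subsection{Floer cohomology}

\begin{lemma}\label{l:ML}
For $|t|$ small the following hold.
\begin{enumerate}
\item $\Hom(M^\varepsilon_\alpha,L^\varepsilon_\beta)$ is free of rank $\delta_{\alpha\beta}$.
\item $\Hom(M^\varepsilon_\alpha,M^\varepsilon_\beta)$ is finitely generated. It equals $\ZZ$ if $\alpha=\beta$, and vanishes if $\alpha\ne\beta$ and $\varepsilon c_\alpha\ge\varepsilon c_\beta$.
\item $M^\varepsilon_\alpha$ meets $X^+_{\le\alpha}$ in exactly one point. This point lies in $X^+_\alpha$, and the intersection is transverse.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\varepsilon=+$ and drop it from the notation. The boundary of $M_\alpha(C)$ lies in $\{H>0\}$. The flow of $v$ preserves this set and is positive there. By Lemma \ref{l:cells}(3) it carries $\partial_\infty M_\alpha(C)$ towards $\Lambda$. We use this isotopy in (F2).

(1) The isotopy never meets $\partial_\infty L_\beta\subset\{H<0\}$, so the group is $HF(M_\alpha,L_\beta)$. Since $N^+$ and $N^-$ are disjoint, all intersections lie in $\{\psi<R\}$. Now apply Lemma \ref{l:cells}(1).

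(2) Fix $C$. Some neighbourhood $U$ of $\Lambda^-$ is disjoint from the forward orbit of $\partial_\infty M_\alpha(C)$, and also from the projection of $M_\alpha(C)\cap\{\psi\ge R\}$. Choose $C'>C$ so large that the part $\{f\ge C'\}$ of the $\beta$-th cell projects into $U$. By (F2), the group is $HF(M_\alpha(C),M_\beta(C'))$, which is finitely generated.

By the choice of $U$, any intersection point lies in the unmodified part of $M_\beta(C')$, where $H_t=c_\beta t$. On $M_\alpha(C)$ we have $H_t\ge c_\alpha t$, with equality only on the $\alpha$-th cell. Distinct cells are disjoint. So there are no intersections if $\alpha\ne\beta$ and $c_\alpha\ge c_\beta$.

If $\alpha=\beta$, increase $C$ to just below $C'$. The boundaries stay disjoint, by Lemma \ref{l:cyl}. We obtain the Floer cohomology of a small positive push-off of a disc with the disc itself, which is $\ZZ$.

(3) There are no intersections in $\{\psi\ge R\}$. By Lemma \ref{l:cells}(2), the others converge to $p_\alpha$ as $t\to0$. Near $p_\alpha$, the set $X^+_{\le\alpha}$ coincides with $X^+_\alpha$, and $M_\alpha$ converges smoothly to the transverse submanifold $X^-_\alpha$.
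\end{proof}

The smooth locus of $X^+$ has one connected component for each cell. Suppose each of them has a cocore $D_\beta$, meeting $X^+$ at a point $q_\beta$. Two Lagrangian germs transverse to $X^+$ at $q_\beta$ are related by a compactly supported Hamiltonian isotopy fixing $X^+$. (In a cotangent chart, cut off a function of the fibre variables which vanishes to second order.) So we may assume that near $q_\beta$ the cocore is a holomorphic Lagrangian disc $B_0$. We give $D_\beta$ the grading which is canonical on $B_0$. We give $L^\varepsilon_\alpha$ the canonical grading of its cell, shifted by $d$.

\begin{proposition}\label{p:pure}
For suitable $R$ and $N^\pm$, and for $|t|$ small, $\Hom(D_\beta,L^\varepsilon_\alpha)$ is free of rank $n_{\alpha\beta}$ and concentrated in degree zero. This holds for both signs $\varepsilon$.
\end{proposition}

\begin{proof}
Take $R>\psi(q_\beta)$ for all $\beta$, and take $N^+$ disjoint from all the cocores. Increasing $C$ is then a negative isotopy of $L^\varepsilon_\alpha$ to which (F2) applies. So the group is $HF(D_\beta,L^\varepsilon_\alpha(C))$. All intersections lie in $\{\psi<R\}$, and by Lemma \ref{l:cells}(2) they converge to $q_\beta$ as $t\to0$.

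Using a fibrewise Darboux chart, extend $B_0$ to a holomorphic family of Lagrangian discs $B_t\subset Y_t$. The discs $\Phi_t^{-1}(B_t)$ converge smoothly to $B_0$. Hence a compactly supported Hamiltonian perturbation, whose size tends to zero with $t$, makes $D_\beta$ agree with $\Phi_t^{-1}(B_t)$ in a fixed neighbourhood of $q_\beta$. For small $t$ the intersection points are then those of $B_t$ with $Y^+_{\alpha,t}$. A small translation of $B_t$ in the chart makes them transverse.

By conservation of intersection numbers in a holomorphic family, there are $n_{\alpha\beta}$ such points. Both Lagrangians are holomorphic there, so every point has index $d$ before the shift. The Floer complex therefore lies in degree zero.
\end{proof}

\section{The algebra of cocores}\label{s:algebra}

\subsection{Two exceptional collections}

\begin{proof}[Proof of Theorem \ref{t:hw} when cocores exist]
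Let $\cT$ be the category of twisted complexes over $\cW(X,\Lambda)$. By (F3) it is generated by the $D_\alpha$. Let $\cT_{>\alpha}$ be the subcategory generated by the $D_\gamma$ with $\gamma>\alpha$.

Perturb $M^\varepsilon_\alpha$ so that it meets $X^+$ transversely at smooth points, and apply (F3) and Lemma \ref{l:ML}(3). After choosing its grading suitably, we find that
\begin{equation}\label{eq:tri}
\text{$M^\varepsilon_\alpha$ is a twisted complex on one copy of $D_\alpha$ and shifts of the $D_\gamma$ with $\gamma>\alpha$.}
\end{equation}
By descending induction, $\cT_{>\alpha}$ is generated by the $M^\varepsilon_\gamma$ with $\gamma>\alpha$, for either sign. By Lemma \ref{l:ML}(2), the $M^+_\alpha$ and the $M^-_\alpha$ are thus full exceptional collections, in opposite orders:
\begin{equation}\label{eq:orth}
\Hom(\cT_{>\alpha},M^+_\alpha)=0,\qquad\Hom(M^-_\alpha,\cT_{>\alpha})=0 .
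\end{equation}

It follows from \eqref{eq:tri} and \eqref{eq:orth} that $\Hom(M^-_\alpha,M^+_\beta)=0$ for $\alpha\neq\beta$, and that
\[
\Hom(M^-_\alpha,M^+_\alpha)\cong\Hom(D_\alpha,M^+_\alpha)\cong\Hom(M^+_\alpha,M^+_\alpha)=\ZZ .
\]
Proposition \ref{p:pure} gives $\Hom(\cT_{>\alpha},L^\varepsilon_\alpha)=0$. Hence $\Hom(M^\varepsilon_\alpha,L^\varepsilon_\alpha)\cong\Hom(D_\alpha,L^\varepsilon_\alpha)$ is $\ZZ$ in degree zero. By Lemma \ref{l:ML}(1), the collection $(L^\varepsilon_\alpha)$ is therefore dual to $(M^\varepsilon_\alpha)$. In particular both $(M^+_\alpha)$ and $(L^-_\alpha)$ are dual to $(M^-_\alpha)$. The dual of a full exceptional collection is unique, so we may put
\[
\Delta_\alpha:=M^+_\alpha\cong L^-_\alpha,\qquad\nabla_\alpha:=L^+_\alpha .
\]
We have $\Hom(\Delta_\alpha,\nabla_\beta)=\ZZ^{\delta_{\alpha\beta}}$ in degree zero, and Proposition \ref{p:pure} now applies to both families.

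Any $K\in\cT$ has a filtration with subquotients $\Delta_\alpha\otimes V_\alpha$, where the $V_\alpha$ are perfect complexes of abelian groups and larger $\alpha$ occur as subobjects. Mapping to $\nabla_\alpha$ shows that $V_\alpha$ is dual to the morphism complex from $K$ to $\nabla_\alpha$. So $D_\beta$ is filtered by $n_{\alpha\beta}$ unshifted copies of each $\Delta_\alpha$. Since $\Hom(D_\gamma,\Delta_\alpha)$ is free of rank $n_{\alpha\gamma}$ in degree zero, $\Hom(D_\gamma,D_\beta)$ is free of rank $\sum_\alpha n_{\alpha\beta}n_{\alpha\gamma}$ in degree zero.

Put $D=\bigoplus D_\alpha$ and $A=\Hom(D,D)$, and let $e_\alpha$ be the projection to $D_\alpha$. An $A_\infty$-algebra with cohomology in degree zero is formal. So $D^\pi\cW(X,\Lambda)$ is the category of perfect complexes of right $A$-modules.

The $\Delta_\alpha$ become modules which are free over $\ZZ$. They have endomorphism ring $\ZZ$, and there are no maps from $\Delta_\alpha$ to $\Delta_\beta$ for $\alpha>\beta$. The projective module $e_\beta A$ surjects onto $\Delta_\beta$, with kernel filtered by the $\Delta_\alpha$ with $\alpha>\beta$. These are the axioms of a split quasi-hereditary algebra \cite[Section 4.1]{Rou}, and the dual collection $(\nabla_\alpha)$ consists of the costandard modules. Such an algebra has finite global dimension, so its perfect complexes form $D^b(\mathrm{mod}\text{-}A)$. Together with \eqref{eq:FS}, this proves the theorem.
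\end{proof}

Note that $e_\beta A$ may be decomposable, so $A$ need not be basic.

\subsection{Stabilisation}

\begin{proof}[Completion of the proof of Theorem \ref{t:hw}]
Replace $\bS$ by its double cover, which does not change $\theta$. Let $X'=X\times\CC^2$, where $\CC^2$ has $\bS$-weights $(n/2,n/2)$ and $\bT$-weights $(1,-1)$. This is a conical symplectic resolution with the same numbers $n_{\alpha\beta}$, and its attracting set is $X^+\times\CC\times0$. Every component of that set reaches infinity. So the linking discs of the stop are cocores, and the theorem holds for $X'$.

The stopped manifold $\CC^2$ is $T^*\RR^2$, and the plane $P=0\times\CC$ is a cotangent fibre, with endomorphisms $\ZZ$. By (F4), the product with $P$ is a fully faithful functor $\cW(X,\Lambda)\to\cW(X',\Lambda')$.

Lemma \ref{l:ML} did not use cocores, so it applies to $X$. The product $M^\varepsilon_\alpha\times P$ is made cylindrical by a perturbation near the end of $P$, which is far from $X^+\times\CC\times0$. So this product satisfies \eqref{eq:tri}. These products therefore generate, and the functor is an equivalence on twisted complexes.

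Finally, \eqref{eq:tri} and \eqref{eq:orth} determine $M^\varepsilon_\alpha$, and Lemma \ref{l:ML}(1) then determines $L^\varepsilon_\alpha$ up to shift. So the equivalence matches the objects built from the cells of $X$ with those built from the cells of $X'$.
\end{proof}

\section{From microsheaves to category $\cO$}\label{s:RH}

In this section $X$ is polarised, coefficients are in $\CC$, and $A$ stands for $A\otimes\CC$. We work on the complex contact manifold $\mathsf V=(X\times\CC,\ \lambda+dz)$. The relation between homogeneous quantisations and microdifferential operators goes back to \cite{PS,KR}, and \cite[Theorem 1.2]{CKNS2} gives a Riemann--Hilbert correspondence for analytic regular modules. Category $\cO$ is algebraic, and regularity is not part of its definition, so we give the comparison in detail. Passing to $\mathsf V$ adds a monodromy parameter on both sides, which we cancel at the end.

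\subsection{Category $\cO$}
Let $\cQ$ be the $\bS$-equivariant quantisation of $X$ with period $\frac12c_1(\mathcal K)$. It is a sheaf of $\CC[[h]]$-algebras, with $h$ of weight $n$. Let $\xi\in\Gamma(h^{-1}\cQ)$ be the quantum moment map of $\bT$. By \cite[Definition 3.15]{BLPW}, $\cO$ consists of the $\bS$-equivariant $\cQ[h^{-1/n}]$-modules which are supported on $X^+$ and have an equivariant coherent lattice preserved by $\xi$. We use one result about it \cite[Section 5.3]{BLPW}: $\cO$ is the category of modules over a finite-dimensional algebra, and it has $|X^\bT|$ simple objects.

Let $\tilde\cO$ be defined in the same way using $\cQ[h^{-1}]$. Extension and restriction of scalars are exact biadjoint functors $\Ind:\tilde\cO\to\cO$ and $\Res:\cO\to\tilde\cO$. Every object $N'$ of $\cO$ is a summand of $\Ind\Res N'$, and
\begin{equation}\label{eq:resind}
\Res\Ind N=\textstyle\bigoplus_{j\in\ZZ/n}N\langle j\rangle,
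\end{equation}
where $\langle j\rangle$ twists by a character of $\bS$. It follows that $\tilde\cO$ is also the category of modules over a finite-dimensional algebra.

The support of any module considered below is a union of closures of cells. We call the largest $\alpha$ which occurs the \emph{label} of the module.

\subsection{Regular microdifferential modules}
Let $\cE$ be Kashiwara's algebroid of microdifferential operators on $\mathsf V$ \cite{Kas}. Let $\cR$ be the category of regular holonomic $\cE$-modules, twisted by the $\pm1$-gerbe $b$, which are supported on $X^+\times0$.

\begin{proposition}\label{p:betti}
$\cR$ is equivalent to the category of finite-dimensional $A[m^{\pm1}]$-modules, where $m$ is a central variable. The multiplicity of a module $M$ along $X^+_\alpha$ is $\dim e_\alpha M$.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.4]{GPS3}, the category of microsheaves on the subanalytic relative core of a stably polarised analytic Liouville manifold with cocores is the module category of $\cW^{op}$. The cocores corepresent the microstalks. Apply this to $X'$. The contractible smooth factor $\CC\times0$ does not change microsheaves. So by Theorem \ref{t:hw}, the category $\mu sh(X^+)$ is the derived category of left $A$-modules. The microstalk along $X^+_\alpha$ is $M\mapsto e_\alpha M[k_\alpha]$, for some integer $k_\alpha$. The Maslov datum used here comes from $T^{1/2}$, and it is the canonical one twisted by $b$ \cite[Section 3]{CKNS1}.

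Let $\lambda_1$ be the Liouville form of the weight one action. Then $\lambda_1=\lambda+dg$, where $g$ is a moment map which vanishes on $X^+$. The symplectisation of $\mathsf V$ is $X\times\CC\times\CC^\times$ with the form $p(\lambda+dz)$. Using the weight one action, the map
\[
(x,z,p)\mapsto(p\cdot x,\ z-g(x),\ p)
\]
identifies it with the product of $(X,\lambda_1)$ and $(\CC\times\CC^\times,\ p\,dz)$. It preserves $X^+\times0\times\CC^\times$. Since $g$ vanishes on $X^+$, the forms $\lambda$ and $\lambda_1$ define the same microsheaves on $X^+$. So microsheaves on $X^+\times0\times\CC^\times$ are local systems on $\CC^\times$ with values in $\mu sh(X^+)$. In other words, they are pairs $(M,m)$ with $m$ an automorphism of $M$.

By \cite[Theorem 1.5]{CKNS1}, microsheaves with complex Lagrangian support on a complex symplectisation carry a $t$-structure, defined by the degrees of the microstalks. By \cite[Theorem 1.1]{CKNS2}, the finite rank objects of the heart form a stack equivalent to that of regular holonomic $\cE$-modules. Both statements are local on $\mathsf V$, so they persist after twisting by $b$.

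It remains to control the shifts $k_\alpha$. The category $\mu sh(X^+)$ is a retract of the category of pairs, so it inherits a $t$-structure in which microstalks are exact. An object corepresenting an exact functor lies in non-positive degrees, and hence so do its microstalks. Thus $e_\beta Ae_\alpha\neq0$ implies $k_\alpha\le k_\beta$. By Theorem \ref{t:hw}, $e_\beta Ae_\alpha$ and $e_\alpha Ae_\beta$ have the same dimension, so in fact $k_\alpha=k_\beta$. Therefore $A$ is a product of algebras on each of which $k_\alpha$ is constant. After shifting each factor, the heart consists of the pairs with $M$ in degree zero.
\end{proof}

The head of $\Delta_\alpha$ has a one-dimensional $e_\alpha$-part, and is killed by $e_\beta$ for $\beta>\alpha$. The same holds for its linear dual. Hence $\cR$ has a simple object $R_\alpha$ with label $\alpha$ and multiplicity one along $X^+_\alpha$. Moreover, each block of $\cR$ contains at most one simple object with a given label.

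\subsection{Quantisations as microdifferential operators}
Let $\hat\cE$ be the formal version of $\cE$. We also write $E$ for the derivation of $\cQ$ generating the action of $\bS$.

\begin{lemma}\label{l:algebroid}
There is a sheaf of algebras $\cA$ on $\mathsf V$, locally isomorphic to formal microdifferential operators, which is topologically generated by $\cQ^{an}[h^{-1}]$ and an element $z$ with $[z,a]=hE(a)/n$. Modules over $\cA$ are equivalent to $b$-twisted modules over $\hat\cE$.
\end{lemma}

\begin{proof}
In a contact Darboux chart with Reeb coordinate $\tau$, the centraliser of $h=\partial_\tau^{-1}$ in $\hat\cE$ is the standard local quantisation. We identify it with $\cQ^{an}[h^{-1}]$. The derivations $E/n$ and $\operatorname{ad}(\tau\partial_\tau)$ agree on $h$, so locally they differ by $\operatorname{ad}(a/h)$ for some $a\in\cQ^{an}$. Take $z=\tau+a$, with the constant term chosen so that its symbol is the coordinate $z$.

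A change of charts extends to $\hat\cE$. The extension carries one choice of $z$ to the other up to an element of $h\CC[[h]]$, and we remove this by translating $\tau$. The corrected extension is unique, so the charts glue. This defines $\cA$, for any period.

The quantisation $\cQ_0$ of period zero has an equivariant anti-involution with $h^*=-h$ (\cite[Section 2.3]{Los2}, \cite[Section 3]{BPW}). It extends to the corresponding algebra $\cA_0$, with $z^*=z$. Recall that $\cE$ is glued from charts with anti-involution, using two facts \cite{Kas}. Any two such charts are locally $*$-isomorphic. A $*$-automorphism which is trivial on symbols is conjugation by a unique operator $P$ with principal symbol $1$ and $P^*P=1$. Both facts hold for formal operators. So local $*$-isomorphisms between $\cA_0$ and the charts assemble to an equivalence $\cA_0\simeq\hat\cE$, as in the uniqueness theorem \cite[Theorem 3.3]{Pol}.

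Now regard $\mathcal K$, through its local square roots, as a torsor for the \'etale sheaf $\mathcal O_X^\times/\pm1$. Since $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$, it lifts uniquely and equivariantly to a torsor for $\cQ_0^\times/\pm1$. Twisting $\cQ_0$ by this torsor gives an equivariant quantisation $\cQ'$, together with an invertible $b$-twisted $(\cQ',\cQ_0)$-bimodule. This bimodule carries an infinitesimal action of $\bS$, so it extends to the algebras obtained by adjoining $z$.

It remains to compute the period $\kappa$ of $\cQ'$. The opposite algebra has period $-\kappa$, and it is obtained in the same way from $\mathcal K^{-1}$. So $\cQ'$ and its opposite are related by an untwisted bimodule quantising $\mathcal K$. Such a bimodule shifts the period by the first Chern class \cite[Section 5.1]{BPW}, whence $2\kappa=\pm c_1(\mathcal K)$. Starting from $\mathcal K^{-1}$ if necessary, we get $\cQ'\cong\cQ$.
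\end{proof}

\subsection{Algebraisation}

\begin{lemma}\label{l:gaga}
Analytification is an equivalence on $\bS$-equivariant coherent $\cQ$-modules without $h$-torsion.
\end{lemma}

\begin{proof}
The variety $X$ is projective over a cone with positive weights. By relative GAGA, each weight space in the cohomology of an equivariant coherent sheaf is unchanged by analytification. Working order by order in $h$, homogeneous analytic sections of an algebraic equivariant coherent $\cQ$-module are therefore algebraic.

Let $N$ be an analytic module. By Grauert's theorem, a sufficiently positive twist of $N/hN$ is relatively generated and has no higher direct images near the vertex. By equivariance this holds everywhere, and finitely many homogeneous sections generate. They lift order by order in $h$. So $N$ is a quotient of a finite sum of quantised line bundles. Repeating this for the kernel gives a presentation of $N$, whose maps are algebraic by the first paragraph. Such presentations also give full faithfulness.
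\end{proof}

Let $\cC$ be the category of pairs $(N,y)$, where $N\in\tilde\cO$ and $y\in\End(N)$ has eigenvalues in the strip $\{0\le\re<1\}$.

\begin{proposition}\label{p:derham}
There is an equivalence $\cR\simeq\cC$ which preserves supports.
\end{proposition}

\begin{proof}
\emph{Step 1: $\cC$ embeds in $\cA$-modules.} Given $(N,y)$, let $E_N$ generate the action of $\bS$, and let $z$ act on $N^{an}$ by $h(E_N+y)/n$. Since $\End(N)$ is finite-dimensional, some equivariant lattice is preserved by $y$. On it $z$ is topologically nilpotent, so we obtain an $\cA$-module supported on $z=0$.

The operator $E_N+y$ integrates to an action of the universal cover of $\bS$, whose monodromy is $\exp(2\pi\sqrt{-1}\,y)$. An $\cA$-linear map commutes with these actions. So it commutes with $y$, and is $\bS$-equivariant. It preserves lattices up to a fixed power of $h$ near the compact core, and hence everywhere. By Lemma \ref{l:gaga} it is algebraic. Thus our functor is exact and fully faithful.

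\emph{Step 2: $\cR$ embeds in $\cC$.} We use two theorems of Kashiwara and Kawai on regular holonomic modules. First, such a module $M$ has a canonical coherent lattice, which is preserved by the first order operators whose symbols vanish on the support \cite[Theorem 5.1.6]{KK}. Second, for $M$ and $M'$ regular, the map
\[
R\mathcal Hom_{\cE}(M,M')\to R\mathcal Hom_{\cE}(M,\hat\cE\otimes_\cE M')
\]
is an isomorphism \cite[Chapter VI]{KK}. By the second theorem and Lemma \ref{l:algebroid}, the completion $M\mapsto\hat M$ embeds $\cR$ in $\cA$-modules, exactly and fully faithfully, with image closed under extensions.

By the first theorem, $\hat M$ has a lattice preserved by $\xi$ and by $nh^{-1}z$. Modulo $h$ this lattice is killed by $z$, so it is coherent over $\cQ^{an}$. Order by order in $h$, the operator $nh^{-1}z$ integrates to an action of the universal cover of $\bS$. The monodromy lies in $\End(M)$, which is finite-dimensional by Proposition \ref{p:betti}. Write it as $\exp(2\pi\sqrt{-1}\,y)$, where $y$ is a polynomial in the monodromy with eigenvalues in the strip. Then $nh^{-1}z-y$ integrates to an action of $\bS$. By Lemma \ref{l:gaga}, $\hat M$ comes from $\cC$.

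We obtain an exact fully faithful functor $\Psi:\cR\to\cC$. It preserves supports and multiplicities, and its image is closed under extensions. Since $\mathsf V$ has a global contact form, the operators of order $c\in\CC$ generate an invertible $\cE$-bimodule. Tensoring with it preserves $\cR$, and after completion it is the twist by conjugation with $h^{-c}$. So the image of $\Psi$ is also closed under adding constants to $E_N+y$.

\emph{Step 3: essential surjectivity.} Write $\Psi(R_\alpha)=(N_\alpha,y)$. Then $\Ind N_\alpha$ has a composition factor with label $\alpha$. As $\cO$ has $|X^\bT|$ simple objects, it has exactly one with each label.

Suppose inductively that all objects of $\cC$ with label less than $\alpha$ lie in the image. In a short exact sequence with middle term $\Psi(R_\alpha)$, one of the outer terms has multiplicity zero along $X^+_\alpha$. That term lies in the image, so it vanishes because $R_\alpha$ is simple. Hence $\Psi(R_\alpha)$ is simple, $y$ is a scalar, and $N_\alpha$ is simple.

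By \eqref{eq:resind}, every composition factor of $\Ind N_\alpha$ has label $\alpha$. Its multiplicity along $X^+_\alpha$ is one, so $\Ind N_\alpha$ is the simple object of $\cO$ with label $\alpha$. If $N\in\tilde\cO$ is simple with label $\alpha$, then $\Ind N_\alpha$ is a composition factor of $\Ind N$. So \eqref{eq:resind} shows that $N\cong N_\alpha\langle j\rangle$ for some $j$.

Thus every simple object of $\cC$ with label $\alpha$ is obtained from $\Psi(R_\alpha)$ by adding a constant to $E_N+y$, and lies in the image. Closure under extensions completes the induction.
\end{proof}

\subsection{Cancelling the monodromy}

\begin{proof}[Proof of Theorem \ref{t:O}]
The blocks of $\cR$ are categories of finite-dimensional $B[[x]]$-modules, where $B$ is the basic algebra of a block of $A$. The blocks of $\cC$ are categories of finite-dimensional $B'[[x']]$-modules, where $B'$ is the basic algebra of a block of $\tilde\cO$. If two blocks correspond under Proposition \ref{p:derham}, then $B[[x]]\cong B'[[x']]$.

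The centres $Z_B$ and $Z_{B'}$ are local and finite-dimensional. Passing to centres modulo nilpotents gives $\CC[[x]]\cong\CC[[x']]$. So $x'\in Z_B[[x]]$ has nilpotent constant term and invertible linear term. By Weierstrass division $Z_B[[x]]/(x')\cong Z_B$, and hence
\[
B'\cong B[[x]]/(x')\cong B .
\]
Therefore every block of $\tilde\cO$ is equivalent to the block of $A$ with the same set of labels, and every block of $A$ occurs. No block of $\tilde\cO$ has two simple objects with the same label.

By adjunction and \eqref{eq:resind},
\[
\Hom(\Ind N,\Ind N')=\textstyle\bigoplus_{j\in\ZZ/n}\Hom(N,N'\langle j\rangle).
\]
Since $\Ind N_\alpha$ is simple, the objects $N_\alpha\langle j\rangle$ are pairwise non-isomorphic. So $\ZZ/n$ permutes the blocks of $\tilde\cO$ freely, and its orbits correspond to the blocks of $A$. Choose one block from each orbit. Their sum is equivalent to the category of finite-dimensional $A$-modules, and $\Ind$ is fully faithful on it. It is also essentially surjective, since every object of $\cO$ is a summand of an induced one.

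This identifies $\cO$ with left $A$-modules. The last claim follows from Theorem \ref{t:hw} and linear duality.
\end{proof}

\section{Nilpotent slices}\label{s:slices}

\begin{proof}[Proof of Corollary \ref{c:slices}]
If $\liel=\lieg$ then $Y_e$ is a point and there is nothing to prove. Otherwise, let $G$ be the simply connected group, with Borel subgroup $B$. Take $\liel$ standard, and complete $e$ to the standard principal $\mathfrak{sl}_2$-triple $(e,2\rho^\vee_\liel,f)$ of $\liel$, so that $S_e=e+\lieg^f$. Let $X\subset T^*(G/B)$ be the preimage of $S_e$ under the Springer map. It is a conical symplectic resolution for the Kazhdan action, with $n=2$.

Let $\bT$ act through $\nu$. A fixed point lies over a nilpotent element of the Kostant slice $S_e\cap\liel$, and hence over $e$. A fixed Borel subalgebra containing $e$ meets $\liel$ in the unique Borel of $\liel$ containing $e$. So there are $|W/W_\liel|$ fixed points.

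The twistor deformation for the line bundle of $\eta$ is Grothendieck's simultaneous resolution of $S_e$, restricted to the line $\CC\eta$. Explicitly, $\cP$ is the preimage of $S_e$ under the moment map of $T^*(G/\ker\eta)$, where $\ker\eta\subset B$. Thus $(Y,\pi)$ is $(Y_e,\pi_\nu)$, up to signs which only rotate the page.

Next we check that $X$ is polarised. Its symplectic normal bundle in $T^*(G/B)$ is pulled back from the contractible space $S_e$, so it is trivial. We may therefore take $T^{1/2}$ to be the bundle of cotangent fibres. Its first Chern class is $\pm2\rho$. So $b=0$, and Theorem \ref{t:O} applies to integral periods. The formula $s\cdot x=s\operatorname{Ad}(\rho^\vee(s^{-1}))x$ defines a weight one action on $T^*(G/B)$. It preserves $X$ because $\rho^\vee-\rho^\vee_\liel$ is central in $\liel$, and it commutes with $\bS$ and $\bT$.

At integral periods, the category $\cO$ of $X$ is equivalent to a singular integral block of Bernstein--Gelfand--Gelfand category $\cO$ with stabiliser $W_\liel$. This is due to Losev \cite{Los1} and Webster \cite{Web}; see \cite[Section 9.2]{BLPW}. That block is equivalent to its opposite by the usual duality. So Theorem \ref{t:O} identifies $D^\pi\cFS(\pi_\nu)$ with its bounded derived category.

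By \cite[Theorem 1.1.3]{BGS}, the block is Koszul, and the Ext algebra of its simple objects is $A^\liep$. The Ext algebra of a Koszul algebra is formal, since higher products would have to preserve the internal grading. The simple objects generate the derived category. It is therefore the category of perfect $A^\liep$-modules.
\end{proof}

\begin{thebibliography}{CKNS2}

\bibitem[BGS]{BGS} A.~Beilinson, V.~Ginzburg and W.~Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996).

\bibitem[BLPW]{BLPW} T.~Braden, A.~Licata, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions II: category $\cO$ and symplectic duality}, Ast\'erisque 384 (2016).

\bibitem[BPW]{BPW} T.~Braden, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions I: local and global structure}, Ast\'erisque 384 (2016).

\bibitem[CDGG]{CDGG} B.~Chantraine, G.~Dimitroglou Rizell, P.~Ghiggini and R.~Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

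\bibitem[CGH]{CGH} L.~C\^ot\'e, B.~Gammage and J.~Hilburn, \emph{Hypertoric Fukaya categories and categories $\cO$}, arXiv:2406.01379.

\bibitem[CKNS1]{CKNS1} L.~C\^ot\'e, C.~Kuo, D.~Nadler and V.~Shende, \emph{Perverse microsheaves}, arXiv:2209.12998.

\bibitem[CKNS2]{CKNS2} L.~C\^ot\'e, C.~Kuo, D.~Nadler and V.~Shende, \emph{The microlocal Riemann--Hilbert correspondence for complex contact manifolds}, arXiv:2406.16222.

\bibitem[GPS1]{GPS1} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Covariantly functorial wrapped Floer theory on Liouville sectors}, Publ. Math. IH\'ES 131 (2020).

\bibitem[GPS2]{GPS2} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

\bibitem[GPS3]{GPS3} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).

\bibitem[Jin]{Jin} X.~Jin, \emph{Holomorphic Lagrangian branes correspond to perverse sheaves}, Geom. Topol. 19 (2015).

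\bibitem[Kal]{Kal} D.~Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. 17 (2008).

\bibitem[Kas]{Kas} M.~Kashiwara, \emph{Quantization of contact manifolds}, Publ. Res. Inst. Math. Sci. 32 (1996).

\bibitem[KK]{KK} M.~Kashiwara and T.~Kawai, \emph{On holonomic systems of microdifferential equations III: systems with regular singularities}, Publ. Res. Inst. Math. Sci. 17 (1981).

\bibitem[KR]{KR} M.~Kashiwara and R.~Rouquier, \emph{Microlocalization of rational Cherednik algebras}, Duke Math. J. 144 (2008).

\bibitem[Los1]{Los1} I.~Losev, \emph{On the structure of the category $\cO$ for W-algebras}, arXiv:0812.1584.

\bibitem[Los2]{Los2} I.~Losev, \emph{Isomorphisms of quantizations via quantization of resolutions}, Adv. Math. 231 (2012).

\bibitem[MS]{MS} C.~Y.~Mak and I.~Smith, \emph{Fukaya--Seidel categories of Hilbert schemes and parabolic category $\cO$}, arXiv:1907.07624.

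\bibitem[MO]{MO} D.~Maulik and A.~Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).

\bibitem[NZ]{NZ} D.~Nadler and E.~Zaslow, \emph{Constructible sheaves and the Fukaya category}, J. Amer. Math. Soc. 22 (2009).

\bibitem[Nam]{Nam} Y.~Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem[Pol]{Pol} P.~Polesello, \emph{Uniqueness of quantization of complex contact manifolds}, preprint.

\bibitem[PS]{PS} P.~Polesello and P.~Schapira, \emph{Stacks of quantization-deformation modules on complex symplectic manifolds}, Int. Math. Res. Not. (2004).

\bibitem[Rou]{Rou} R.~Rouquier, \emph{$q$-Schur algebras and complex reflection groups}, Mosc. Math. J. 8 (2008).

\bibitem[SV]{SV} J.~Solomon and M.~Verbitsky, \emph{Locality in the Fukaya category of a hyperk\"ahler manifold}, Compos. Math. 155 (2019).

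\bibitem[Web]{Web} B.~Webster, \emph{Singular blocks of parabolic category $\cO$ and finite W-algebras}, J. Pure Appl. Algebra 215 (2011).

\end{thebibliography}

\end{document}
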